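\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rs}{\mathrm{s}}
\newcommand{\ra}{\mathrm{a}}

\begin{document}

\title[Separable tests for $\ell_1(\Gamma)$]{Separable tests for $\ell_1(\Gamma)$:\\
Whitehead's problem for Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that a Banach space $X$ is isomorphic to some $\ell_1(\Gamma)$ if $\Ext(X,Y)=0$ for every separable $Y$, or if every separable subspace of $X$ lies in a copy of $\ell_1$. Both results depend on a structure theorem: every $\cL_1$-space has a finite coresolution by spaces $L_1(\mu)$.
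\end{abstract}

\maketitle

\section{Introduction}

Must a separably projective Banach space be projective? Here $X$ is \emph{separably projective} if $\Ext(X,Y)=0$ for all separable $Y$, that is, if an exact sequence of Banach spaces
\[
0\to Y\to Z\to X\to 0
\]
splits whenever $Y$ is separable. It is \emph{projective} if this holds for all $Y$. The projective spaces were identified by K\"othe \cite{Ko}.

\begin{lemma}\label{kothe}
A Banach space is projective if and only if it is isomorphic to a complemented subspace of some $\ell_1(\Gamma)$, and in that case it is itself isomorphic to some $\ell_1(\Gamma')$.
\end{lemma}

Our question is a Banach space form of Whitehead's problem. By Shelah's work \cite{Sh}, ZFC does not decide whether an abelian group $A$ with $\Ext(A,C)=0$ for all countable $C$ is free (see \cite[Chap.~XII]{EM}). The dual question for Banach spaces has a negative answer: $c_0$ and many other spaces are separably injective without being injective \cite{ACCGM}.

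One can also try to recognize $\ell_1(\Gamma)$ from its separable subspaces. In the reflexive range this was done by Johnson, Lindenstrauss and Schechtman \cite[\S6]{JLS}.

\begin{proposition}\label{jls}
Let $1<p<\infty$. If each separable subspace of $X$ is contained in a subspace of $X$ isomorphic to $\ell_p$, then $X$ is isomorphic to some $\ell_p(\Gamma)$.
\end{proposition}

Their proof writes $X$ as an $\ell_p$-sum of separable spaces. That route is not available for $p=1$, since even a subspace of $\ell_1(\Gamma)$ need not be isomorphic to an $\ell_1$-sum of separable spaces \cite{CCM}. The corresponding statements for $c_0(\Gamma)$ and for free abelian groups are false. To our knowledge, neither the case $p=1$ nor the opening question has been settled before. We answer both affirmatively, with no set-theoretic hypothesis and no restriction on the density of $X$.

\smallskip

All Banach spaces are real. An \emph{$L$-space} is a space isometric to some $L_1(\mu)$, and $L_1$ stands for $L_1[0,1]$. A space is \emph{$\lambda$-injective} if it is the range of a projection of norm at most $\lambda$ from every space containing it. We use the $\cL_1$-spaces through the theorem of Lindenstrauss and Rosenthal \cite{LR} that $X$ is an $\cL_1$-space if and only if $X^*$ is $\lambda$-injective for some $\lambda$.

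The hypothesis of either question easily implies that $X$ is an $\cL_1$-space. Our first theorem shows that any such space is only finitely many steps away from the $L$-spaces. In particular its pure injective dimension, one of the dimensions considered by Wodzicki \cite{Wo}, is finite.

\begin{theorem}\label{length}
Let $n\geq 1$ and suppose that $X^*$ is $\lambda$-injective for some $\lambda<n+2$. Then there is an exact sequence
\begin{equation}\label{cores}
0\to X\to I^0\to I^1\to\dots\to I^n\to 0
\end{equation}
in which every $I^j$ is an $L$-space. If $\lambda<2$, then $X$ is isomorphic to a complemented subspace of an $L$-space.
\end{theorem}

Let $D_0=L_1$, and let $D_{k+1}$ be the kernel of a metric quotient map $\ell_1\to D_k$. These spaces go back to Lindenstrauss \cite{Li}. In Proposition \ref{sharp} we compare them with Theorem \ref{length}, with the following outcome:

\begin{itemize}
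\item none of the bounds on $\lambda$ in Theorem \ref{length} can be improved;
\item there is no $\lambda$ such that every $\cL_1$-space can be renormed to have a $\lambda$-injective dual;
\item no $\cL_1$-space contains complemented copies of all separable $\cL_1$-spaces.
\end{itemize}

For the opening question it turns out that one separable space is a sufficient test. Let $G$ be the $\ell_1$-sum of a sequence of finite-dimensional spaces which is dense, in every dimension, for the Banach--Mazur distance. Let $N$ be the kernel of a quotient map $\ell_1\to G$, and let $W$ be the $\ell_1$-sum of $N,D_1,D_2,\dots$.

\begin{theorem}\label{white}
The following are equivalent for a Banach space $X$:

(a) $X$ is isomorphic to some $\ell_1(\Gamma)$;

(b) $\Ext(X,Y)=0$ for every separable $Y$;

(c) $\Ext(X,W)=0$;

(d) every operator from $X$ into a separable space factors through $\ell_1$.
\end{theorem}

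Exchanging the two variables in the proof, we obtain the case $p=1$ of Proposition \ref{jls}, under a formally weaker hypothesis.

\begin{theorem}\label{sub}
If every operator from a separable space into $X$ factors through $\ell_1$, then $X$ is isomorphic to some $\ell_1(\Gamma)$. In particular this is so if each separable subspace of $X$ is contained in a subspace of $X$ isomorphic to $\ell_1$.
\end{theorem}

Both proofs end with the argument by which Lewis and Stegall \cite{LS} showed that a complemented subspace of an $L$-space is projective if it has the Radon--Nikod\'ym property. Our task is to supply the complementation.

\section{The length of a coresolution}

This section contains the proof of Theorem \ref{length}. We place $X$ in a complex of $L$-spaces and average $r!$ maps, each homotopic to the identity, to get one of small norm. The outcome resembles Neeman's theorem \cite{Ne} that a pure exact complex of projective modules is contractible, although we do not use that theorem. Two standard facts are needed.

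\smallskip

(F1) If $L$ is an $L$-space, then $L^*$ is $1$-injective, $L^{**}$ is an $L$-space, and $L^{**}=L\oplus_1L^{\rs}$ for a unique subspace $L^{\rs}$, which is again an $L$-space (see \cite[Chaps.~I, IV]{HWW}). By uniqueness, $(L\oplus_1M)^{\rs}=L^{\rs}\oplus_1M^{\rs}$.

\smallskip

(F2) If $0\to F'\to F\to F''\to0$ is exact and $F''$ is an $\cL_1$-space, then the dual sequence splits. Hence every operator from $F'$ into a space complemented in its bidual extends to $F$, and $F'$ is an $\cL_1$-space if $F$ is one (cf.\ \cite{Li,LR}).

\smallskip

We write $\eta$ for the canonical embedding of a space in its bidual. If $T:L\to M$ is an operator between $L$-spaces, then $T^{**}$ agrees with $T$ on $L$, and on $L^{\rs}$ it has components $T^{\ra}:L^{\rs}\to M$ and $T^{\rs}:L^{\rs}\to M^{\rs}$. We have
\[
\|T^{\rs}\|\leq\|T\|,\qquad (ST)^{\rs}=S^{\rs}T^{\rs},\qquad
(ST)^{\ra}=ST^{\ra}+S^{\ra}T^{\rs}.
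\]

\begin{lemma}\label{complex}
Suppose that $X^*$ is $\lambda$-injective. There are an exact complex $E$ of $L$-spaces, with differentials $d_k:E_k\to E_{k-1}$ $(k\in\mathbb Z)$, and operators $h_k:E_k\to E_{k+1}^{**}$, such that $\ker d_{-1}$ is isomorphic to $X$,
\begin{equation}\label{homot}
d_{k+1}^{**}h_k+h_{k-1}d_k=\eta\qquad(k\in\mathbb Z),
\end{equation}
and $\|d_{k+1}\|\leq1$, $\|h_k\|\leq\lambda+k+1$ for all $k\geq0$.
\end{lemma}

\begin{proof}
Take a metric quotient map $q:E_0=\ell_1(\Gamma_0)\to X$. The isometry $q^*$ has a left inverse $p$ of norm at most $\lambda$. Then $s=p^*\eta:X\to E_0^{**}$ satisfies $q^{**}s=\eta$ and $\|s\|\leq\lambda$. Thus $s$ is an isomorphic embedding, and $s^*$ has the right inverse $q^{***}\eta_{X^*}$. So $(E_0^{**}/sX)^*=\ker s^*$ is complemented in an injective space.

We have shown that every $\cL_1$-space embeds in an $L$-space with an $\cL_1$-space as quotient. Repeating this gives an exact sequence
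\[
0\to X\overset{j}{\to}E_{-1}\overset{d_{-1}}{\to}E_{-2}\overset{d_{-2}}{\to}\cdots
\]
in which the $E_k$ are $L$-spaces and all kernels are $\cL_1$-spaces. Put $d_0=jq$. For $k\geq0$, let $d_{k+1}$ be a metric quotient map of a space $E_{k+1}=\ell_1(\Gamma_{k+1})$ onto $\ker d_k$.

By (F2) there is $h_{-1}$ with $h_{-1}j=s$. Then $\eta-d_0^{**}h_{-1}$ vanishes on $jX=\ker d_{-1}$. Suppose that $k\leq-1$ and that $\eta-d_{k+1}^{**}h_k$ vanishes on $\ker d_k$. This operator induces one on the range of $d_k$, and by (F2) the latter has an extension $h_{k-1}$ to $E_{k-1}$. This gives (\ref{homot}) for $k$. Applying $d_k^{**}$ to (\ref{homot}) shows that $\eta-d_k^{**}h_{k-1}$ vanishes on $\ker d_{k-1}$, so the construction continues.

Now let $k\geq0$ and assume (\ref{homot}) for $k-1$. The operator $u_k=\eta-h_{k-1}d_k$ satisfies $d_k^{**}u_k=h_{k-2}d_{k-1}d_k=0$. Since $d_k$ has closed range, $u_k$ takes values in $(\ker d_k)^{\perp\perp}$. The closed unit ball of this space is the image under $d_{k+1}^{**}$ of the closed unit ball of $E_{k+1}^{**}$. Lifting the images of the unit vectors of $\ell_1(\Gamma_k)$, we get $h_k$ with $d_{k+1}^{**}h_k=u_k$ and $\|h_k\|\leq\|u_k\|$. The required estimate follows, because $\|u_0\|=\|\eta-sq\|\leq1+\lambda$ and $\|u_k\|\leq1+\|h_{k-1}\|$ for $k\geq1$.
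\end{proof}

Fix $E$ and $h$ as in the lemma. A \emph{map of degree $r$} from a complex $F$ to a complex $F'$ is a family $f$ of operators $f_k:F_k\to F'_{k+r}$; no uniform bound is required. Writing $d$ for both differentials, we put $[d,f]=df-(-1)^rfd$. We call $f$ \emph{closed} if $[d,f]=0$, and we write $f\simeq f'$ if $f-f'=[d,g]$ for some $g$. The relation $\simeq$ is preserved by composition with closed maps. For complexes of $L$-spaces, closedness and $\simeq$ are also preserved by $f\mapsto f^{\rs}$.

\begin{definition}
Let $[r]=\{1,\dots,r\}$. An \emph{$r$-cube over $E$} is a complex $(F,\partial)$ in which each $F_k$ is an $\ell_1$-sum of $L$-spaces $F_{S,k}$ $(S\subseteq[r])$, such that:
\begin{itemize}
\item the component $\partial_{T,S}:F_S\to F_T$ of $\partial$ is zero unless $T\subseteq S$;
\item $(F_\emptyset,\partial_{\emptyset,\emptyset})=(E,d)$;
\item $\|\partial_k\|=\|d_k\|$ for all $k$.
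\end{itemize}
\end{definition}

In a cube, each $F_S$ is a complex with differential $\partial_{S,S}$. For a permutation $\pi$ of $[r]$, put $S_i=\{\pi(1),\dots,\pi(i)\}$ and
\[
\Delta_\pi=\partial_{S_0,S_1}\partial_{S_1,S_2}\cdots\partial_{S_{r-1},S_r}:F_{[r]}\to E.
\]
This map has degree $-r$. For $r=0$ it is the identity.

\begin{lemma}\label{paths}
In any $r$-cube over $E$, the maps $\Delta_\pi$ are closed, $\Delta_\pi\simeq\sgn(\pi)\Delta_{\mathrm{id}}$, and
\[
\sum_\pi\|\Delta_\pi x\|\leq\|d_{k+1}\|\cdots\|d_{k+r}\|\,\|x\|\qquad(x\in F_{[r],k+r}).
\]
\end{lemma}

\begin{proof}
Consider the $(T,S)$ component of the equation $\partial^2=0$, where $T\subseteq S$. If $S\setminus T$ has one element, it says that $\partial_{T,S}$ is closed. So $\Delta_\pi$ is closed. If $S\setminus T$ has two elements $a,b$, it says that
\[
\partial_{T,T\cup\{a\}}\partial_{T\cup\{a\},S}+\partial_{T,T\cup\{b\}}\partial_{T\cup\{b\},S}
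=-(\partial_{T,T}\partial_{T,S}+\partial_{T,S}\partial_{S,S})\simeq0.
\]
Hence $\Delta_\pi\simeq-\Delta_{\pi'}$ when $\pi'$ arises from $\pi$ by exchanging $\pi(i)$ and $\pi(i+1)$. This proves the second assertion. For the third, apply $r$ times the relation
\[
\sum_T\|\partial_{T,S}y\|=\|\partial y\|\leq\|d_i\|\,\|y\|\qquad(y\in F_{S,i}),
\]
noting that distinct permutations give distinct chains $S_0\subset\dots\subset S_r$.
\end{proof}

\begin{lemma}\label{cube}
For each $r\geq0$ there are an $r$-cube $F$ over $E$, a permutation $\pi$, and a closed map $\sigma:E\to F_{[r]}$ of degree $r$, such that $\Delta_\pi\sigma\simeq1$ and $\|\sigma_k\|\leq\|h_k\|\cdots\|h_{k+r-1}\|$ for all $k$.
\end{lemma}

\begin{proof}
The map $d^{\ra}:E^{\rs}\to E$ is closed, since $dd^{\ra}+d^{\ra}d^{\rs}=(dd)^{\ra}=0$. Write $h=g+t$, where $g:E\to E$ and $t:E\to E^{\rs}$. The two components of (\ref{homot}) are
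\[
d^{\rs}t+td=0,\qquad d^{\ra}t+dg+gd=1.
\]
Thus $t$ is closed, $d^{\ra}t\simeq1$, and $\|t_k\|\leq\|h_k\|$.

For $r=0$ take $F=E$ and $\sigma=1$. Given $F,\pi,\sigma$ for $r$, let $F'=F^{**}$, with differential $\partial^{**}$, and decompose it by
\[
F'_S=F_S,\qquad F'_{S\cup\{r+1\}}=(F_S)^{\rs}\qquad(S\subseteq[r]).
\]
The components of $\partial^{**}$ which may be non-zero are
\[
\partial_{T,S}:F_S\to F_T,\qquad
\partial_{T,S}^{\ra}:F_S^{\rs}\to F_T,\qquad
\partial_{T,S}^{\rs}:F_S^{\rs}\to F_T^{\rs},
\]
with $T\subseteq S$. So $F'$ is an $(r+1)$-cube over $E$. For the permutation $\pi'=(r+1,\pi(1),\dots,\pi(r))$ we have $\Delta_{\pi'}=d^{\ra}(\Delta_\pi)^{\rs}$. The map $\sigma'=\sigma^{\rs}t$ is closed and satisfies $\|\sigma'_k\|\leq\|\sigma_{k+1}\|\,\|h_k\|$. Moreover
\[
\Delta_{\pi'}\sigma'=d^{\ra}(\Delta_\pi\sigma)^{\rs}t\simeq d^{\ra}t\simeq1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{length}]
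Let $m=n+2>\lambda$, where we allow $n=0$ in order to cover the last assertion. For $l\geq1$, apply Lemma \ref{cube} with $r=m+l$ and set
\[
\Theta=\frac1{r!}\sum_\rho\sgn(\rho)\sgn(\pi)\,\Delta_\rho\sigma,
\]
the sum being over all permutations of $[r]$. By Lemma \ref{paths}, $\Theta$ is closed, $\Theta\simeq1$, and
\[
\|\Theta_{-m}\|\leq\frac1{(m+l)!}\prod_{k=-m}^{l-1}\|d_{k+1}\|\,\|h_k\|
\leq\frac{c}{m!}\prod_{i=1}^{l}\frac{i+\lambda}{i+m}.
\]
Here $c$ is the product of the factors with $k<0$, and so does not depend on $l$. As $\lambda<m$, the right-hand side tends to $0$ when $l\to\infty$. Fix $l$ such that $\|\Theta_{-m}\|<1$, and write $1-\Theta=dg+gd$.

The space $Z=\ker d_{-m}$ is invariant under $\Theta$. On $Z$, the operator $dg=1-\Theta$ is invertible. So $d_{1-m}:E_{1-m}\to Z$ has a right inverse, and $Z'=\ker d_{-n-1}$ is complemented in $E_{-n-1}$.

If $n=0$, then $Z'$ is isomorphic to $X$ and we have finished. If $n\geq1$, we have an exact sequence
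\[
0\to X\to E_{-1}\to\dots\to E_{-n}\to Z'\to0.
\]
Let $M$ be the $\ell_1$-sum of countably many copies of $E_{-n-1}$. By Pe\l czy\'nski's decomposition method, $Z'\oplus M$ is isomorphic to the $L$-space $M$. Adding $M$ to the last two terms, with the identity between the two copies, gives (\ref{cores}).
\end{proof}

Conversely, if there is an exact sequence (\ref{cores}), then (F2), applied from right to left, shows that all its kernels are $\cL_1$-spaces, and hence that $X$ is one. So these coresolutions characterize the $\cL_1$-spaces. The next proposition justifies the three items listed after Theorem \ref{length}.

\begin{proposition}\label{sharp}
Let $k\geq1$. Then $D_k^*$ is $(k+1)$-injective. If $X^*$ is $\lambda$-injective for some $\lambda<k+1$, or if $X$ has a coresolution (\ref{cores}) with $n<k$, then no complemented subspace of $X$ is isomorphic to $D_k$.
\end{proposition}

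\begin{proof}
The space $D_0^*$ is $1$-injective. If $D_i^*$ is $(i+1)$-injective, there is a projection $p$ of $\ell_\infty$ onto $D_{i+1}^\perp$ with $\|p\|\leq i+1$. Then $1-p$ induces a right inverse, of norm at most $i+2$, for the restriction map $\ell_\infty\to D_{i+1}^*$. So $D_{i+1}^*$ is $(i+2)$-injective.

Next we recall Wodzicki's observation that $\Ext^k(L_1,D_k)\neq0$ (see \cite[\S4]{CCG}). If $D_{i+1}$ were projective, it would be complemented in $\ell_1$ by (F2), and $D_i$ would be projective. As $L_1$ is not projective, no $D_i$ is. Hence $\Ext^k(L_1,D_k)\cong\Ext(D_{k-1},D_k)\neq0$.

On the other hand, (F2) gives $\Ext^i(L_1,Y)\cong\Ext(D_{i-1},Y)=0$ for $i\geq1$ whenever $Y$ is complemented in its bidual. Under either hypothesis, using Theorem \ref{length} for the first, $X$ has a coresolution of length less than $k$ by such spaces. So $\Ext^k(L_1,X)=0$, and the same holds for the complemented subspaces of $X$.
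\end{proof}

\section{Theorem \ref{white}: first reductions}

In Theorem \ref{white} it is clear that (a) implies (b) and that (b) implies (c). If $Y=\ell_1/Y'$ and $\Ext(X,Y')=0$, then every operator $X\to Y$ lifts to $\ell_1$. So (b) implies (d), and each of (c) and (d) implies:

\smallskip

$(*)$ \emph{every operator from $X$ into one of the spaces $G,D_0,D_1,\dots$ factors through $\ell_1$.}

\smallskip

\noindent We assume $(*)$ in this section and the next, and we shall deduce (a). Note that an operator which factors through $\ell_1$ lifts through every quotient map. The first step is a familiar compactness argument (cf.\ \cite[\S5]{CCG}).

\begin{lemma}
$X$ is an $\cL_1$-space.
\end{lemma}

\begin{proof}
By $(*)$ and the open mapping theorem, there is $c$ such that every $T:X\to G$ lifts through a fixed metric quotient map $\ell_1\to G$ with norm at most $c\|T\|$. Let $H\subseteq X^*$ be finite-dimensional. Since $H^*$ is $2$-isomorphic to a $1$-complemented subspace of $G$, the canonical map $X\to H^*$ factors through $\ell_1$ with constant $2c$. Its adjoint, the inclusion of $H$ in $X^*$, therefore factors through $\ell_\infty$ with constant $2c$. So for any $Z\supseteq X^*$ there is an operator $T_H:Z\to X^*$ of norm at most $2c$ which is the identity on $H$. A pointwise weak$^*$ cluster point of the net $(T_H)$ is a projection onto $X^*$.
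\end{proof}

Let $\cB(Y,Z)$ be the space of operators from $Y$ to $Z$. For an $L$-space $I$, let $\cR(I,Y)$ consist of the operators $I\to Y$ which factor through some $\ell_1(\Gamma)$, with the operator norm. This is functorial in both variables.

Every $L$-space $I$ is an $\ell_1$-sum of spaces $L_1(\mu_i)$, with the $\mu_i$ probability measures. By the Lewis--Stegall theorem, an operator $T$ on $L_1(\mu_i)$ factors through some $\ell_1(\Gamma)$ if and only if it has a bounded strongly measurable density, and it then factors through $\ell_1$ with constant $2\|T\|$ (see \cite{LS}, or \cite[III.1.8]{DU} and its proof). Therefore, isometrically,
\begin{equation}\label{rep}
\cR(I,Y)=\Big(\bigoplus_iL_\infty(\mu_i;Y)\Big)_{\ell_\infty},
\end{equation}
where $L_\infty(\mu_i;Y)$ is the Bochner space.

In particular $\cR(I,Y)$ is complete, and it equals $\cB(I,Y)$ if $Y$ has the Radon--Nikod\'ym property. Moreover the functor $\cR(I,\cdot)$ is exact: it preserves kernels by (\ref{rep}), and it preserves surjections because $\ell_1(\Gamma)$ is projective.

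By Theorem \ref{length} we may fix a coresolution (\ref{cores}) of $X$.

\begin{definition}
For a Banach space $Y$, let $C(Y)$ be the complex
\[
0\to\cR(I^n,Y)\to\dots\to\cR(I^0,Y)\to\cB(X,Y)\to0
\]
induced by (\ref{cores}), with $\cR(I^j,Y)$ in degree $j$ and $\cB(X,Y)$ in degree $-1$. We say that $Y$ is \emph{admissible} if $C(Y)$ is exact.
\end{definition}

\begin{lemma}\label{L1}
$L_1$ is admissible.
\end{lemma}

\begin{proof}
We have $\cR(I^j,\ell_1)=\cB(I^j,\ell_1)$, and the kernels in (\ref{cores}) are $\cL_1$-spaces. So $C(\ell_1)$ is exact by (F2). For each $k$, the sequence of complexes
\[
0\to C(D_{k+1})\to C(\ell_1)\to C(D_k)\to0
\]
is exact, the surjectivity in degree $-1$ coming from $(*)$. Thus $H_j(C(D_k))\cong H_{j-1}(C(D_{k+1}))$. For $j\geq-1$ we get $H_j(C(L_1))\cong H_{-2}(C(D_{j+2}))=0$.
\end{proof}

\begin{lemma}\label{reduce}
If every $L$-space is admissible, then $X$ is isomorphic to some $\ell_1(\Gamma)$.
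\end{lemma}

\begin{proof}
Let $0\to Y'\to Y\to Y''\to0$ be exact, with $Y$ and $Y''$ admissible. Every operator $X\to Y''$ extends to a member of $\cR(I^0,Y'')$, and so lifts to $Y$. Hence $0\to C(Y')\to C(Y)\to C(Y'')\to0$ is exact, and $Y'$ is admissible.

Applying this to the kernels of (\ref{cores}), from right to left, we find that $X$ is admissible. So the identity of $X$ extends to a member of $\cR(I^0,X)$. It therefore factors through some $\ell_1(\Gamma)$, and Lemma \ref{kothe} applies.
\end{proof}

\section{Every $L$-space is admissible}

We pass from $L_1$ to an arbitrary $L$-space by an inverse limit. To control exactness we use a bounded version of the usual complex for derived limits (cf.\ \cite{Je}).

Let $\Lambda$ be a partially ordered set in which every countable subset has an upper bound. A \emph{system} $V$ consists of Banach spaces $V_\alpha$ ($\alpha\in\Lambda$) and contractions $r_{\alpha\beta}:V_\beta\to V_\alpha$ ($\alpha\leq\beta$) such that $r_{\alpha\alpha}=1$ and $r_{\alpha\beta}r_{\beta\gamma}=r_{\alpha\gamma}$. A morphism of systems is a uniformly bounded family of operators commuting with these maps. A finite sequence of systems is \emph{exact} if it is exact at every $\alpha$ and there is a constant $c$, independent of $\alpha$, such that each element $v$ of a kernel has a preimage of norm at most $c\|v\|$.

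A \emph{$k$-cochain} of $V$ is a bounded family $z(\alpha_0,\dots,\alpha_k)\in V_{\alpha_0}$, indexed by the chains $\alpha_0\leq\dots\leq\alpha_k$. Cochains carry the supremum norm, and the coboundary is
\begin{multline*}
\delta z(\alpha_0,\dots,\alpha_{k+1})=r_{\alpha_0\alpha_1}z(\alpha_1,\dots,\alpha_{k+1})\\
+\sum_{i=1}^{k+1}(-1)^iz(\alpha_0,\dots,\widehat{\alpha_i},\dots,\alpha_{k+1}).
\end{multline*}
We write $H^k(V)$ for the cohomology. Thus $H^0(V)=\lim V$ is the space of bounded coherent families. We call $V$ \emph{acyclic} if $H^k(V)=0$ for all $k\geq1$. A short exact sequence of systems gives a short exact sequence of cochain complexes, and hence a long exact sequence in cohomology.

\begin{lemma}\label{shift}
Let $0\to V^0\to\dots\to V^p\to0$ be an exact sequence of systems.

(a) If $V^0,\dots,V^{p-1}$ are acyclic, then the sequence of limits is exact.

(b) If $V^1,\dots,V^p$ are acyclic and the sequence of limits is exact, then $V^0$ is acyclic.
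\end{lemma}

\begin{proof}
Let $K^j$ be the kernel at $V^j$, so that $K^1\cong V^0$ and $K^p=V^p$. Use the long exact sequences of $0\to K^j\to V^j\to K^{j+1}\to0$ for $1\leq j<p$. In (a) they show, by upward induction, that each $K^j$ is acyclic and that $\lim V^j\to\lim K^{j+1}$ is onto. In (b) these maps are onto by hypothesis, so $H^1(K^j)=0$. Also $H^{k+1}(K^j)\cong H^k(K^{j+1})$ for $k\geq1$, and downward induction finishes the proof.
\end{proof}

Let $M$ be an $L$-space, written as the $\ell_1$-sum of spaces $L_1(\Omega_i,\Sigma_i,\nu_i)$ ($i\in J$) over probability spaces. We take for $\Lambda$ the set of families $\alpha=(\Sigma_i^\alpha:i\in J_\alpha)$, where $J_\alpha\subseteq J$ is countable and $\Sigma_i^\alpha$ is a countably generated sub-$\sigma$-algebra of $\Sigma_i$. The order is inclusion, both of the index sets and of the $\sigma$-algebras.

Let $M_\alpha\subseteq M$ be the $\ell_1$-sum of the $L_1(\Omega_i,\Sigma_i^\alpha,\nu_i)$ ($i\in J_\alpha$). Let $P_\alpha:M\to M_\alpha$ be conditional expectation in the coordinates from $J_\alpha$ and zero in the others. Then $M=\bigcup_\alpha M_\alpha$, and $P_\alpha P_\beta=P_\alpha$ for $\alpha\leq\beta$. By martingale convergence, the $P_\alpha$ converge strongly along every increasing sequence of indices.

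For a Banach space $Y$ and an $L$-space $I$ we obtain four systems. In $\cB(Y,M_\bullet)$ and $\cR(I,M_\bullet)$ the maps are composition with $P_\alpha$. In $\cB(M_\bullet,Y)$ and $\cR(M_\bullet,Y)$ they are restriction.

\begin{lemma}\label{limits}
The limits of these four systems are naturally $\cB(Y,M)$, $\cR(I,M)$, $\cB(M,Y)$ and $\cR(M,Y)$, respectively.
\end{lemma}

\begin{proof}
A net in a Banach space which converges along every increasing sequence of indices is Cauchy, and hence converges. Let $x_\alpha\in M_\alpha$ satisfy $P_\alpha x_\beta=x_\alpha$ for $\alpha\leq\beta$. An increasing sequence $(\alpha_k)$ has an upper bound $\beta$, and so $x_{\alpha_k}=P_{\alpha_k}x_\beta$ converges. Therefore $(x_\alpha)$ converges, and its limit is the unique $x\in M$ with $P_\alpha x=x_\alpha$ for all $\alpha$. This gives the first assertion.

For a probability measure $\mu$, the same argument works in $L_1(\mu;M)$, by dominated convergence. The closed balls of $L_\infty(\mu;M)$ are closed in $L_1(\mu;M)$, so (\ref{rep}) gives the second assertion. The third holds because $M$ is the directed union of the $M_\alpha$.

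For the fourth, let $T\in\cB(M,Y)$ have all its restrictions in the spaces $\cR(M_\alpha,Y)$, and fix $i\in J$. For $\alpha$ with $i\in J_\alpha$, let $f_\alpha$ be the density of $T$ on $L_1(\Omega_i,\Sigma_i^\alpha,\nu_i)$. Along an increasing sequence with upper bound $\beta$, the $f_\alpha$ are conditional expectations of $f_\beta$, so they converge in $L_1(\nu_i;Y)$ (see \cite[\S V.2]{DU}). Hence the net $(f_\alpha)$ converges, and its limit is a density for $T$ on $L_1(\nu_i)$.
\end{proof}

The remaining ingredient does not involve $X$. Its proof is deferred to the next section.

\begin{claim}\label{acyclic}
For any $L$-spaces $I$ and $M$, the systems $\cR(I,M_\bullet)$ and $\cR(M_\bullet,I)$ are acyclic.
\end{claim}

Granting this, we complete the proof of Theorem \ref{white}. Each $M_\alpha$ is a separable $L$-space, and so is isometric to a $1$-complemented subspace of $L_1$. Hence $C(M_\alpha)$ is a retract of $C(L_1)$ by contractive chain maps. By Lemma \ref{L1}, and the open mapping theorem applied to $C(L_1)$, the sequence of systems
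\[
0\to\cR(I^n,M_\bullet)\to\dots\to\cR(I^0,M_\bullet)\to\cB(X,M_\bullet)\to0
\]
is exact. By Claim \ref{acyclic} and Lemma \ref{shift}(a), its sequence of limits is exact. That sequence is $C(M)$, by Lemma \ref{limits}. So every $L$-space is admissible, and Lemma \ref{reduce} gives (a).

\section{Proof of Claim \ref{acyclic}}

We first treat systems of $L$-spaces, which we call \emph{$L$-systems}. The spaces in Claim \ref{acyclic} carry $L_\infty$-norms, and to reach them we shall need primitives that can be localized to measurable sets.

A \emph{tail} of $\Lambda$ is a set $\{\beta:\beta\geq\alpha\}$. Fix an ultrafilter $\cU$ on $\Lambda$ containing all tails. For systems indexed by a tail we use the restriction of $\cU$.

\begin{lemma}\label{primitive}
There are constants $c_k$ $(k\geq1)$ and, for every $L$-system $V$ indexed by $\Lambda$ or by a tail, linear maps $\Phi_k^V$ from $k$-cocycles to $(k-1)$-cochains, such that:

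(a) $\delta\Phi_k^Vz=z$ and $\|\Phi_k^Vz\|\leq c_k\|z\|$;

(b) $\Phi_k$ commutes with restriction to tails;

(c) if $V=V'\oplus_1V''$ is a sum of $L$-systems, then $\Phi_k^V=\Phi_k^{V'}\oplus\Phi_k^{V''}$.
\end{lemma}

\begin{proof}
Along with $V$ we have the $L$-systems $V^{**}=(V_\alpha^{**},r_{\alpha\beta}^{**})$ and $V^{\rs}=(V_\alpha^{\rs},r_{\alpha\beta}^{\rs})$. For a cochain $u$ of $V^{**}$, let $u^{\rs}$ be the cochain of $V^{\rs}$ obtained by projecting each value. The map $u\mapsto u^{\rs}$ commutes with $\delta$, and its kernel consists of the cochains of $V$. The inclusions $V_\alpha^{\rs}\subseteq V_\alpha^{**}$ give it an isometric right inverse $\iota$, which need not commute with $\delta$.

Given a $k$-cocycle $z$ of $V$, define a cochain of $V^{**}$ by
\begin{equation}\label{ultra}
u(\alpha_0,\dots,\alpha_{k-1})=(-1)^k\,w^*\text{-}\lim_{\beta\to\cU}z(\alpha_0,\dots,\alpha_{k-1},\beta).
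\end{equation}
Then $\|u\|\leq\|z\|$. The maps $r_{\alpha_0\alpha_1}^{**}$ are weak$^*$ continuous, so taking the limit in $\delta z(\alpha_0,\dots,\alpha_k,\beta)=0$ gives $\delta u=z$. In particular $u^{\rs}$ is a $(k-1)$-cocycle of $V^{\rs}$. We remove this singular part by induction on $k$, for all $V$ at once.

Let $k=1$ and $y=u^{\rs}\in\lim V^{\rs}$. The numbers $\|y_\alpha\|$ are bounded and non-decreasing in $\alpha$. Since countable sets of indices have upper bounds, the supremum is attained at some $\alpha^*$. For $\alpha^*\leq\alpha\leq\beta$ we have
\[
\|r_{\alpha\beta}^{\ra}y_\beta\|+\|y_\alpha\|=\|r_{\alpha\beta}^{**}y_\beta\|\leq\|y_\beta\|=\|y_\alpha\|,
\]
and therefore $r_{\alpha\beta}^{**}y_\beta=y_\alpha$. It follows that, for every $\alpha$, the vector $r_{\alpha\beta}^{**}y_\beta$ is constant for all sufficiently large $\beta$. Call its eventual value $\hat y_\alpha$. Then $\hat y$ belongs to $\lim V^{**}$, depends linearly on $y$, and satisfies $\hat y^{\rs}=y$ and $\|\hat y\|\leq\|y\|$. So
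\[
\Phi_1^Vz=u-\hat y
\]
is a cochain of $V$, and (a) holds with $c_1=2$.

For $k\geq2$ put
\[
\Phi_k^Vz=u-\delta\iota\,\Phi_{k-1}^{V^{\rs}}(u^{\rs}).
\]
Its singular part is $u^{\rs}-\delta\Phi_{k-1}^{V^{\rs}}(u^{\rs})=0$, so it is a cochain of $V$. Its coboundary is $z$, and (a) holds with $c_k=1+kc_{k-1}$.

The operations used are the limit (\ref{ultra}), the passage to singular parts, $\iota$, $\delta$, and the eventual value $y\mapsto\hat y$. Each of them commutes with restriction to tails. By (F1), each acts coordinatewise on $V'\oplus_1V''$. So (b) and (c) follow by the same induction.
\end{proof}

\begin{lemma}\label{local}
Let $(\Omega,\Sigma,\mu)$ be a probability space, let $(\Sigma_\alpha:\alpha\in\Lambda)$ be an increasing family of sub-$\sigma$-algebras, and let $V$ be an $L$-system. Let $U$ be the system $U_\alpha=L_\infty(\Omega,\Sigma_\alpha,\mu;V_\alpha)$, with maps $f\mapsto\mathbb E(r_{\alpha\beta}\circ f\mid\Sigma_\alpha)$. Then for $k\geq1$, every $k$-cocycle $z$ of $U$ is the coboundary of a cochain of norm at most $c_k\|z\|$.
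\end{lemma}

\begin{proof}
The spaces $U'_\alpha=L_1(\Omega,\Sigma_\alpha,\mu;V_\alpha)$, with the same maps, form an $L$-system, and $z$ is a cocycle of it. Put $w=\Phi_k^{U'}z$, so that $\delta w=z$.

Fix $\alpha_0\leq\dots\leq\alpha_{k-1}$, let $f=w(\alpha_0,\dots,\alpha_{k-1})$, and let $A\in\Sigma_{\alpha_0}$. On the tail of $\alpha_0$, the system $U'$ is the $\ell_1$-sum of the $L$-systems of functions supported on $A$ and on $\Omega\setminus A$. Let $z'$ be the restriction of $z$ to this tail. By Lemma \ref{primitive}(b) and (c),
\[
1_Af=\Phi_k(1_Az')(\alpha_0,\dots,\alpha_{k-1}).
\]
All values of $1_Az'$ have $L_1$-norm at most $\mu(A)\|z\|$, where $\|z\|$ is computed in $U$. Hence
\[
\int_A\|f(\omega)\|\,d\mu(\omega)\leq c_k\,\mu(A)\|z\|.
\]
This holds for all $A\in\Sigma_{\alpha_0}$, and $f$ is $\Sigma_{\alpha_0}$-measurable. So $\|f(\omega)\|\leq c_k\|z\|$ almost everywhere. Thus $w$ is a cochain of $U$ with the required norm.
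\end{proof}

The constants $c_k$ do not depend on the system, so any $\ell_\infty$-sum of systems of the kind in Lemma \ref{local} is acyclic. By (\ref{rep}), both systems in Claim \ref{acyclic} are such sums.

\begin{itemize}
\item For $\cR(I,M_\bullet)$, the summands are the systems $L_\infty(\mu_i;M_\alpha)$. Here the $\sigma$-algebras are constant, and $V_\alpha=M_\alpha$ with the maps $P_\alpha$.

\item For $\cR(M_\bullet,I)$, there is one summand for each $i\in J$, over $(\Omega_i,\Sigma_i,\nu_i)$. If $i\in J_\alpha$ we take $\Sigma_\alpha=\Sigma_i^\alpha$ and $V_\alpha=I$, with identity maps between the copies of $I$. Otherwise we take the trivial $\sigma$-algebra and $V_\alpha=0$. Restricting an operator amounts to taking the conditional expectation of its density.
\end{itemize}

This proves Claim \ref{acyclic}, and with it Theorem \ref{white}.

\section{Proof of Theorem \ref{sub}}

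We drop $(*)$ and assume instead that every operator from a separable space into $X$ factors through $\ell_1$. Then each separable subspace of $X$ embeds in $\ell_1$. The Radon--Nikod\'ym property passes to subspaces and is determined by separable subspaces \cite[\S III.3]{DU}, so $X$ has this property.

Let $q:\ell_1(\Gamma)\to X$ be a quotient map. For each separable subspace $S\subseteq X$, the inclusion of $S$ has a lifting $s_S:S\to\ell_1(\Gamma)$. Any countably many separable subspaces lie in a single one, so the liftings can be chosen uniformly bounded. Take an ultrafilter containing the tails of the directed set of separable subspaces, and define
\[
(pf)(x)=\lim_Sf(s_Sx)\qquad(f\in\ell_\infty(\Gamma),\ x\in X).
\]
Then $p$ is a left inverse of $q^*$, so $X$ is an $\cL_1$-space. By Theorem \ref{length} we may again fix a coresolution (\ref{cores}). For a Banach space $F$, let $C'(F)$ be the complex
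\[
0\to\cB(F,X)\to\cB(F,I^0)\to\dots\to\cB(F,I^n)\to0.
\]

First we show that $C'(L_1)$ is exact. The complex $C'(\ell_1)$ is exact because $\ell_1$ is projective. By (F2), every operator from $D_{k+1}$ into $I^j$ or into $\ell_1$ extends to the space $\ell_1$ containing $D_{k+1}$. So does every operator $D_{k+1}\to X$, since it factors through $\ell_1$. Hence
\[
0\to C'(D_k)\to C'(\ell_1)\to C'(D_{k+1})\to0
\]
is exact, and $H^j(C'(D_k))\cong H^{j-1}(C'(D_{k+1}))$. Iterating as in Lemma \ref{L1}, we see that $C'(L_1)$ has no cohomology.

Next let $M$ be any $L$-space, and consider the sequences of systems
\begin{gather}
0\to\cR(M_\bullet,X)\to\cR(M_\bullet,I^0)\to\dots\to\cR(M_\bullet,I^n)\to0,\label{seqR}\\
0\to\cB(M_\bullet,X)\to\cB(M_\bullet,I^0)\to\dots\to\cB(M_\bullet,I^n)\to0.\label{seqB}
\end{gather}
The corresponding sequences for $L_1$ are exact, and each $M_\alpha$ is isometric to a $1$-complemented subspace of $L_1$. So both sequences of systems are exact.

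By Lemma \ref{limits} and the exactness of $\cR(M,\cdot)$, the limits of (\ref{seqR}) form an exact sequence. Claim \ref{acyclic} and Lemma \ref{shift}(b) then show that $\cR(M_\bullet,X)$ is acyclic. This system equals $\cB(M_\bullet,X)$, because $X$ has the Radon--Nikod\'ym property.

The systems $\cB(M_\bullet,I^j)$ are acyclic too. Indeed, let $Q$ be a projection of $(I^j)^{**}$ onto $I^j$. As in (\ref{ultra}), a $k$-cocycle $z$ is the coboundary of the cochain
\[
w(\alpha_0,\dots,\alpha_{k-1})x=(-1)^kQ\Big(w^*\text{-}\lim_{\beta\to\cU}z(\alpha_0,\dots,\alpha_{k-1},\beta)x\Big)\qquad(x\in M_{\alpha_0}).
\]
Here the maps of the system are restrictions, so they commute with $Q$ and with the limit. Applying Lemmas \ref{shift}(a) and \ref{limits} to (\ref{seqB}), we conclude that $C'(M)$ is exact. It follows that $C'(F)$ is exact whenever $F$ is complemented in an $L$-space.

Finally let $X^j$ be the kernel of (\ref{cores}) at $I^j$, so that $X^0\cong X$ and $X^n=I^n$. Suppose that $0\leq j<n$ and that $X^{j+1}$ is complemented in $I^{j+1}$. The inclusion of $X^{j+1}$ in $I^{j+1}$ is a cocycle of the exact complex $C'(X^{j+1})$, so it lifts to $I^j$. Thus $I^j\to X^{j+1}$ has a right inverse, and $X^j$ is complemented in $I^j$. By downward induction, the embedding $X\to I^0$ has a left inverse. This left inverse belongs to $\cB(I^0,X)=\cR(I^0,X)$. So the identity of $X$ factors through some $\ell_1(\Gamma)$, and Lemma \ref{kothe} completes the proof.

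\end{document}
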